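\documentclass[12pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cO{{\mathcal O}}
\newcommand\cU{{\mathcal U}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fm{\mathfrak{m}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Proj{Proj}

\title{Kodaira vanishing on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
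We construct Calabi--Yau threefolds of Picard number one in
characteristic $2$ on which the Kodaira vanishing theorem fails, both in
degree $1$ and in degree $2$. In every odd characteristic, we show that
$H^1(X,L^{-1}) = 0$ for all Calabi--Yau threefolds $X$ and all ample line
bundles $L$.
\end{abstract}

\section{Introduction}
\label{sec:int}

The Kodaira vanishing theorem fails in characteristic $p > 0$, already for
surfaces (see \cite{Raynaud}). It does hold for K3 surfaces, and this raises
the question of its validity for \emph{Calabi--Yau threefolds}, i.e., smooth
projective threefolds $X$ such that $\omega_X \simeq \cO_X$ and
$H^1(X,\cO_X) = H^2(X,\cO_X) = 0$. Explicitly, do $H^1(X,L^{-1})$ and
$H^2(X,L^{-1})$ vanish for every ample line bundle $L$ on $X$? Takayama has
studied this question in \cite{Ta10,Ta12,Ta13}, and records it as an open
problem in \cite[\S 2.3]{Ta17}. The following is known:

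\begin{itemize}

\item
If $p \geq 3$ and $X$ lifts to the Witt vectors of length $2$, then both
groups vanish by \cite{DI}. This applies to threefolds of finite height
(see \cite{Yobuko}), but some Calabi--Yau threefolds admit no such lift
(see \cite{Hirokado,Ek03}).

\item
The group $H^1(X,L^{-1})$ vanishes if $p \geq 11$, by \cite[II.6.2]{Kollar}.
In small characteristics, it is known to vanish under further assumptions,
e.g., when $X$ is Hirokado's threefold in characteristic $3$ and
$L^{\otimes 3}$ has a non-zero section (see \cite{Ta12,Ta13}).

\item
For $p \geq 5$, there are counterexamples among Calabi--Yau varieties of
dimension $2p$ and $2p+1$ (see \cite{AZ}).

\end{itemize}

We answer the question in the negative, and we determine the characteristics
in which vanishing holds in degree $1$:

\begin{itemize}

\item
If $p = 2$, then there is a Calabi--Yau threefold $X$ of Picard number one
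with an ample line bundle $L$ such that $H^1(X,L^{-1}) \neq 0$ and
$H^2(X,L^{-2}) \neq 0$ (Theorem \ref{thm:two}).

\item
If $p \geq 3$, then $H^1(X,L^{-1}) = 0$ for every Calabi--Yau threefold $X$
and every ample line bundle $L$ (Theorem \ref{thm:odd}).

\end{itemize}

The threefolds of the first statement do not lift to characteristic $0$, and
their cotangent bundle contains an ample line bundle (Corollary
\ref{cor:lift}). They are the case $p = 2$ of a construction which yields,
for any $p$, smooth projective varieties of dimension $3p-3$ with torsion
canonical class, on which Kodaira vanishing fails in all intermediate degrees
(Proposition \ref{prop:all}). On the other hand, vanishing in degree $1$
holds for such varieties of dimension at most $p-2$ (Proposition
\ref{prop:large}). So the least dimension of a counterexample in degree $1$
with torsion canonical class lies between $p-1$ and $3p-3$.

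Our examples are quotients of complete intersections by a vector field.
Such quotients were used by Hirokado in \cite{Hirokado}. The closest earlier
work is the construction by Waldron and Witaszek \cite{WW} of a Fano fourfold
in characteristic $2$ with $H^1(\cO) \neq 0$. They use the same derivation
$\sum x_i^2 \, \partial/\partial x_i$, and the first terms of the complex
\eqref{eqn:res} below. Moreover, the threefold of Example \ref{ex:explicit}
is a divisor in their fourfold, although it is not considered in \cite{WW}.

The main difficulty in the second statement is the case $p = 3$. Following
Ekedahl \cite{Ek88} and Koll\'ar \cite[II.6]{Kollar}, a non-zero class in
$H^1(X,L^{-1})$ yields an inseparable covering $Y \to X$. Here $Y$ is a Fano
threefold of index $2$, so the usual bounds from bend and break give no
contradiction. Also, $Y$ may be non-normal. If $Y$ is normal, we show that it
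is a cubic hypersurface, which is excluded by a Chern number. Otherwise, we
study the curves of degree $1$ on $Y$, and use repeatedly that the degree of
$Y$ is a multiple of $3$.

Section \ref{sec:prel} collects facts on inseparable coverings and rational
curves, and settles the case $p \geq 5$. The examples are constructed in
Section \ref{sec:quot}. Section \ref{sec:three} is independent of the
examples, and deals with characteristic $3$.

Two questions remain. Our methods say nothing about $H^2(X,L^{-1})$ when $p$
is odd: does it vanish on every Calabi--Yau threefold? And is there a
Calabi--Yau threefold in characteristic $2$ which violates Kodaira vanishing
and has a torsion-free Picard group?

\section{Preliminaries}
\label{sec:prel}

We work over an algebraically closed field $k$ of characteristic $p > 0$.
A \emph{variety} is an integral separated $k$-scheme of finite type, and
\emph{lci} stands for local complete intersection. Tensor powers of a line
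bundle $L$ are denoted by $L^m$, and its top self-intersection by $(L^n)$.
We use additive notation when computing intersection numbers.

Let $Z$ be a scheme of finite type, $L$ a line bundle on $Z$, and $(Z_i)$ an
open covering. Consider a cocycle
$\xi_{ij} \in \Gamma(Z_i \cap Z_j, L^{-1})$ and sections
$f_i \in \Gamma(Z_i,L^{-p})$ such that $\xi_{ij}^p = f_i - f_j$. Let $z_i$ be
the tautological section on the total space of $L^{-1}$ over $Z_i$. These
total spaces glue to an affine bundle via $z_i - z_j = \xi_{ij}$, in which
the equations $z_i^p = f_i$ define a Cartier divisor $Y$. We say that
$\pi : Y \to Z$ is an \emph{$L$-covering}.

The morphism $\pi$ is bijective, finite and flat of degree $p$. The degree in
$z_i$ yields a filtration of $\pi_*(\cO_Y)$ with quotients
$\cO_Z, L, \ldots, L^{p-1}$. Also, $\Omega^1_{Y/Z} \simeq \pi^*(L)$. If $Z$ is
lci, then so is $Y$, and adjunction gives
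\begin{equation}\label{eqn:can}
\omega_Y \simeq \pi^*(\omega_Z \otimes L^{1-p}).
\end{equation}
The norm $\Pic(Y) \to \Pic(Z)$, composed with $\pi^*$ in either order, is
multiplication by $p$.

The next result is due to Ekedahl, see \cite{Ek88} and \cite[II.6.1]{Kollar}.

\begin{lemma}\label{lem:cover}
Let $Z$ be a normal projective variety of dimension at least $2$, and $L$ an
ample line bundle such that $H^1(Z,L^{-1}) \neq 0$. Then for some $e \geq 0$,
there is an $L^{p^e}$-covering $Y \to Z$ where $Y$ is a variety.
\end{lemma}

\begin{proof}
We have $H^1(Z,L^{-m}) = 0$ for $m \gg 0$, by the lemma of
Enriques--Severi--Zariski. Replacing $L$ with some $L^{p^e}$, we get a
non-zero class $(\xi_{ij})$ killed by Frobenius, and hence an $L$-covering
$Y$. If some $f_i$ is the $p$th power of a rational section of $L^{-1}$, then
so are all of them. Their roots are regular by normality, and $(\xi_{ij})$ is
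a coboundary, a contradiction. So the generic fiber of the flat morphism
$Y \to Z$ is integral, and hence so is $Y$.
\end{proof}

Next, let $Z$ be a projective variety of dimension $n$, and $A$ an ample line
bundle. Degrees of curves are taken relative to $A$. If a point $y \in Z$
lies on some rational curve, we denote by $\ell(y)$ the least degree of such
a curve, and by $H_y$ the scheme of morphisms $g : \bP^1 \to Z$ of degree
$\ell(y)$ such that $g(0) = y$.

\begin{lemma}\label{lem:curves}
With the above notation, the following hold.

\begin{enumerate}

\item[{\rm (i)}]
The fibers of $H_y \to Z$, $g \mapsto g(\infty)$ over $Z \setminus \{ y \}$
have dimension at most $1$. Every irreducible component of $H_y$ has
dimension at most $n+1$; if equality holds, then its curves cover $Z$.

\item[{\rm (ii)}]
If the curves in $H_y$ cover $Z$, then $(A^n) \leq \ell(y)^n \mult_y(Z)$.

\item[{\rm (iii)}]
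If $Z$ is lci, $-K_Z$ is ample and $y$ is a smooth point, then $y$ lies on a
rational curve. Moreover,
$\dim_{[g]} H_y \geq - K_Z \cdot g_*(\bP^1)$ for all $g \in H_y$.

\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Mori's bend and break \cite[Prop.~3.2]{Debarre}, a fiber of dimension
at least $2$ would yield a rational curve through $y$ of degree less than
$\ell(y)$. The bound on dimensions follows, since each component of $H_y$ is
stable under the automorphisms of $(\bP^1,0)$. The curves in a component
cannot degenerate, again by minimality, so their union is closed. It equals
$Z$ when the component has dimension $n+1$.

(ii) If the inequality fails, then a dimension count yields a non-zero
section of $A^m$, for $m \gg 0$, which vanishes at $y$ to order greater than
$m \ell(y)$. This section vanishes on all curves in $H_y$, a contradiction.

(iii) The canonical class of the normalization of $Z$ is the pull-back of
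$K_Z$ minus an effective divisor. So it is negative on a general complete
intersection curve through $y$, and this curve lies in the smooth locus.
By the theorem of Miyaoka and Mori \cite[II.5.14]{Kollar}, there is a
rational curve through $y$. Finally, for any morphism $g$ from $\bP^1$ to an
lci variety whose image meets the smooth locus, we have
$\dim_{[g]} \Hom(\bP^1,Z) \geq - K_Z \cdot g_*(\bP^1) + n$ by
\cite[II.1.3]{Kollar}. The condition $g(0) = y$ is given by $n$ equations.
\end{proof}

\begin{lemma}\label{lem:index}
If $Z$ is lci and $-K_Z - (n+1)A$ is nef, then $(A^n) = 1$.
\end{lemma}

\begin{proof}
For a smooth point $y$, Lemma \ref{lem:curves} gives
$(n+1) \ell(y) \leq \dim H_y \leq n+1$. So $\ell(y) = 1$, the curves in $H_y$
cover $Z$, and $(A^n) \leq 1$.
\end{proof}

This yields a refinement of the bound $p > 2n+1$ which follows from
\cite[II.6.2]{Kollar}:

\begin{proposition}\label{prop:large}
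Let $X$ be a smooth projective variety of dimension $n \geq 2$ such that
$-K_X$ is nef. If $p \geq n+2$, then $H^1(X,L^{-1}) = 0$ for every ample line
bundle $L$.
\end{proposition}

\begin{proof}
Otherwise, after replacing $L$ with a power, Lemma \ref{lem:cover} yields an
$L$-covering $\pi : Y \to X$ where $Y$ is an lci variety. Let $A = \pi^*(L)$.
Then $-K_Y - (n+1)A$ is nef by \eqref{eqn:can}, and
$(A^n) = p \, (L^n) > 1$. This contradicts Lemma \ref{lem:index}.
\end{proof}

Three more known results will be used in Section \ref{sec:three}. They hold
in all characteristics.

A \emph{line} in $Z$ is a rational curve of degree $1$, possibly singular.
A stable map of genus $0$ and degree $1$ has source $\bP^1$ and no
non-trivial automorphism, even infinitesimally. So the lines are parametrized
by a projective scheme, which carries a universal $\bP^1$-bundle with a
morphism to $Z$ (see \cite{AO}).

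Let $W$ be a normal projective variety, $\cU \to H$ a $\bP^1$-bundle over a
projective variety, and $\cU \to W$ a surjective morphism which contracts no
fiber. Say that two points of $W$ are equivalent if they are joined by a
chain of images of fibers. Then there are a dense open subset
$W^0 \subset W$ and a proper surjective morphism $W^0 \to Z^0$ whose fibers
are equivalence classes. Every curve in a fiber is numerically proportional
to the curves of the family (see \cite[IV.4.16, IV.3.13.3]{Kollar}). We call
this morphism the \emph{quotient} of $W$ by the family.

Finally, Fujita's inequality \cite[\S 2]{Fujita} states that
\begin{equation}\label{eqn:fujita}
\dim {\rm Bs} \vert A \vert < n + (A^n) - h^0(Z,A),
\end{equation}
where the empty set has dimension $-1$.

\section{Quotients of complete intersections}
\label{sec:quot}

Let $S = k[x_0,\ldots,x_N]$, and consider the derivation of degree $1$
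\[ D = \sum_{i=0}^N x_i^2 \, \frac{\partial}{\partial x_i}. \]
Since $D^r(x_i) = r! \, x_i^{r+1}$, we have $D^p = 0$. Also, $D$ induces maps
$\cO(m) \to \cO(m+1)$ on $\bP^N$. Let $\Sigma \subset \bP^N$ be the finite set
of points having homogeneous coordinates in $\{ 0,1 \}$. Its complement $U$ is
covered by the affine open subsets $U_{ij}$ where
$x_i x_j (x_i - x_j) \neq 0$.

The local sections $z_i = -1/x_i$ of $\cO(-1)$ satisfy $D(z_i) = 1$. So on
$U_{ij}$, the generator $e = (z_i - z_j)^{-1}$ of $\cO(1)$ is killed by $D$.
The vector field $\partial = e^{-1} D$ and the function $u = e z_i$ satisfy
$\partial^p = 0$ and $\partial(u) = 1$.

Let $Y$ be a closed subscheme of $U$ whose ideal sheaf is stable under these
vector fields, and let $B = \cO(Y \cap U_{ij})$. By Taylor's formula,
\begin{equation}\label{eqn:local}
B = \bigoplus_{r=0}^{p-1} B_0 \, u^r, \quad \text{where} \quad
B_0 = \ker(\partial : B \to B).
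\end{equation}
The spectra of the rings $B_0$ glue to a scheme $X = Y/D$, equipped with a
morphism $\pi : Y \to X$. The kernel of $D$ on $\cO_Y(1)$ is a line bundle $L$
on $X$ with local generator $e$, and $\pi^*(L) = \cO_Y(1)$. By
\eqref{eqn:local}, $\pi$ is the $L$-covering associated with
$\xi_{ij} = z_i - z_j$ and $f_i = z_i^p$. If $Y$ is smooth, then so is $X$, as
$\pi$ is faithfully flat. If $Y$ is projective, then $X$ is projective and
$L$ is ample.

The quotient may be smooth even when $Y$ is singular:

\begin{lemma}\label{lem:bertini}
Let $f$ be a general form of degree $2p$ such that $D(f) = 0$. Then its zero
subscheme $Y$ is contained in $U$, and $Y/D$ is smooth.
\end{lemma}

\begin{proof}
The forms $x_i^{2p}$ are killed by $D$, so $Y$ avoids $\Sigma$. By
\eqref{eqn:local}, $Y/D$ is the zero subscheme of $f$, viewed as a section of
$L^{2p}$ on the smooth variety $U/D$. By the usual dimension count, it
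suffices to show that these sections generate the $1$-jets at every point.

Let $B$ now denote the local ring of $U$ at a closed point, and $B_0$ that of
$U/D$, with maximal ideals $\fm$ and $\fm_0$. After adding a constant to $u$,
we may assume that $u \in \fm$. Then $u \notin \fm^2$ as $\partial(u) = 1$,
and $B_0/(u^p) = B/(u)$. So there are $w_1,\ldots,w_{N-1} \in \fm_0$ such that
\[ \fm = (u,w_1,\ldots,w_{N-1}), \qquad
\fm_0 = (u^p,w_1,\ldots,w_{N-1}). \]
It follows that $B_0 \cap \fm^2 = k u^p + \fm_0^2$.

Choose a quadratic form $h$ such that $h/e^2 \equiv u \bmod \fm^2$. Then
$h^p$ is killed by $D$, and $h^p/e^{2p} \equiv u^p \bmod \fm_0^2$. Next, let
$w$ be one of $1, w_1,\ldots,w_{N-1}$. Choose a form $g$ of degree $p+1$ such
that $g/e^{p+1} \equiv - u^{p-1} w \bmod \fm^{p+1}$. Then $D^{p-1}(g)$ has
degree $2p$ and is killed by $D$. Since
$\partial^{p-1}(\fm^{p+1}) \subset B_0 \cap \fm^2$, we have
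\[ D^{p-1}(g)/e^{2p} = \partial^{p-1}(g/e^{p+1}) \equiv w
\mod k u^p + \fm_0^2. \]
So the images of these forms span $B_0/\fm_0^2$.
\end{proof}

We now compute the cohomology of the powers of $L$. Set $s(2j) = jp$ and
$s(2j+1) = jp+1$. Let $M$ be a graded module over $\Lambda = k[D]/(D^p)$,
where $D$ has degree $1$. We denote by $H^i(M)_m$ the cohomology of the
complex
\[ M_m \stackrel{D}{\longrightarrow} M_{m+1}
\stackrel{D^{p-1}}{\longrightarrow} M_{m+p}
\stackrel{D}{\longrightarrow} M_{m+p+1} \longrightarrow \cdots \]
whose term of degree $i \geq 0$ is $M_{m + s(i)}$. If $M$ is free over
$\Lambda$, then $H^i(M)_m = 0$ for all $i > 0$.

\begin{lemma}\label{lem:coh}
\begin{enumerate}

\item[{\rm (i)}]
For $i > 0$, we have $H^i(S)_m = k$ if $m = -s(i)$, and $H^i(S)_m = 0$
otherwise.

\item[{\rm (ii)}]
Let $Y = \Proj(R) \subset U$ be a complete intersection of dimension
$n \geq 1$, where $R$ is the quotient of $S$ by a $D$-stable ideal generated
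by a regular sequence of forms. Then $H^i(Y/D,L^m) \simeq H^i(R)_m$ for all
$i < n$ and $m \in \bZ$.

\end{enumerate}
\end{lemma}

\begin{proof}
(i) The $\Lambda$-module $x_i k[x_i]$ is free, with basis the $x_i^{jp+1}$ for
$j \geq 0$. If $P$ is free and $Q$ is any $\Lambda$-module, then
$P \otimes_k Q$ is free: the kernels of the powers of $D$ on $Q$ yield a
finite filtration whose quotients are sums of copies of $P$. Since
$S = \bigotimes_i (k \oplus x_i k[x_i])$, it follows that $S$ is the direct
sum of $k$, placed in degree $0$, and a free module.

(ii) By \eqref{eqn:local}, we have an exact sequence of sheaves on $Y/D$
\begin{equation}\label{eqn:res}
0 \longrightarrow L^m \longrightarrow \pi_* \cO_Y(m)
\stackrel{D}{\longrightarrow} \pi_* \cO_Y(m+1)
\stackrel{D^{p-1}}{\longrightarrow} \pi_* \cO_Y(m+p)
\stackrel{D}{\longrightarrow} \cdots
\end{equation}
Moreover, $H^0(Y,\cO_Y(r)) = R_r$ and $H^t(Y,\cO_Y(r)) = 0$ for all $r$ and
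$0 < t < n$. So the assertion follows from the hypercohomology spectral
sequence.
\end{proof}

\begin{proposition}\label{prop:all}
Let $N = 3p-2$, and let $X = Y/D$ be as in Lemma \ref{lem:bertini}.

\begin{enumerate}

\item[{\rm (i)}]
$X$ is a smooth projective variety of dimension $3p-3$ and Picard number
one, and $\omega_X^p \simeq \cO_X$.

\item[{\rm (ii)}]
For $0 < i < 3p-3$, we have $H^i(X,L^m) \neq 0$ if and only if $m = -s(i)$ or
$m = 2p - s(i+1)$. In both cases, this space has dimension $1$.

\end{enumerate}

In particular, Kodaira vanishing fails on $X$ in every degree
$0 < i < \dim(X)$.
\end{proposition}

\begin{proof}
(i) The scheme $X$ is smooth, and connected as so is $Y$. We have
$\omega_Y = \cO_Y(1-p)$, and hence $\pi^*(\omega_X) \simeq \cO_Y$ by
\eqref{eqn:can}. Also, $\Pic(Y) = \bZ$ by \cite[XII.3.7]{SGA2}, since $Y$ is a
hypersurface of dimension at least $3$. As the kernel of $\pi^*$ is killed by
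$p$, this yields the assertions.

(ii) Multiplication by $f$ gives an exact sequence of $\Lambda$-modules
$0 \to S(-2p) \to S \to R \to 0$. For $i > 0$, the induced map
$H^i(S)_{m-2p} \to H^i(S)_m$ is zero, since its source or its target vanishes
by Lemma \ref{lem:coh}. So we get exact sequences
\[ 0 \longrightarrow H^i(S)_m \longrightarrow H^i(X,L^m) \longrightarrow
H^{i+1}(S)_{m-2p} \longrightarrow 0. \]
We conclude by that lemma again, noting that $s(i+1) - s(i) < 2p$.
\end{proof}

\begin{theorem}\label{thm:two}
Assume that $p = 2$. Let $Y \subset \bP^4$ be a general quartic whose equation
is killed by $D$. Then $X = Y/D$ is a Calabi--Yau threefold of Picard number
one. The ample line bundle $L$ satisfies $(L^3) = 2$, $H^0(X,L) = 0$ and
\[ h^1(X,L^m) = \begin{cases} 1 & \text{if } m = -1, 2, \\
0 & \text{otherwise,} \end{cases} \qquad
h^2(X,L^m) = \begin{cases} 1 & \text{if } m = -2, 1, \\
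0 & \text{otherwise.} \end{cases} \]
\end{theorem}

\begin{proof}
Here $s(i) = i$, so the displayed formulas are a special case of Proposition
\ref{prop:all}. In particular, $H^1(X,\cO_X) = H^2(X,\cO_X) = 0$. Since
$\omega_X$ is numerically trivial, we have $\chi(\cO_X) = 0$ by Riemann--Roch.
Thus, $h^0(X,\omega_X) = h^3(X,\cO_X) = 1$, and $\omega_X$ is trivial. Also,
$2 \, (L^3) = \deg(Y) = 4$. Finally, $H^0(X,L)$ is the kernel of
$D : S_1 \to S_2$, which is zero.
\end{proof}

\begin{corollary}\label{cor:lift}
The threefold $X$ of Theorem \ref{thm:two} does not lift to $W_2(k)$, nor
formally to any complete discrete valuation ring of characteristic $0$.
Moreover, $\Omega^1_X$ contains the ample line bundle $L^2$ as a subsheaf.
\end{corollary}

\begin{proof}
A lift to $W_2(k)$ would force $H^1(X,L^{-1}) = 0$ by \cite[Cor.~2.8]{DI}.

For the second assertion, we adapt an argument from \cite{AZ}. As
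$H^2(X,\cO_X) = 0$, the bundle $L$ extends to any formal lift, which is
therefore algebraizable. The generic fiber has trivial canonical bundle, as
$H^1(X,\cO_X) = 0$. By Kodaira vanishing in characteristic $0$, the lift of
$L$ has $h^0 = \chi(X,L) = 1$ on that fiber. This contradicts semicontinuity,
since $H^0(X,L) = 0$.

Finally, the Frobenius map $H^1(X,L^{-1}) \to H^1(X,L^{-2}) = 0$ is not
injective. Twisting the exact sequence
$0 \to \cO_X \to F_* \cO_X \to F_* \Omega^1_X$ by $L^{-1}$, we obtain a
non-zero section of $\Omega^1_X \otimes L^{-2}$.
\end{proof}

\begin{example}\label{ex:explicit}
The equations of \cite{WW} provide a second, explicit example. Let $p = 2$
and $N = 5$. Choose $a_0,\ldots,a_5 \in k$ such that $1,a_0,\ldots,a_5$ are
linearly independent over $\bF_2$, and let $Y$ be the zero subscheme of
\[ f_2 = x_0 x_1 + x_2 x_3 + x_4 x_5 + \sum_{i=0}^5 a_i x_i^2
\quad \text{and} \quad f_3 = D(f_2). \]
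Then $f_2$ has no zero on $\Sigma = \bP^5(\bF_2)$. The gradients of $f_2$ and
$f_3$ are $(x_1,x_0,x_3,\ldots)$ and $(x_1^2,x_0^2,x_3^2,\ldots)$, which are
independent on $U$. So $Y$ is a smooth threefold with $\omega_Y = \cO_Y(-1)$.
Hence $X = Y/D$ is smooth and $\pi^*(\omega_X) \simeq \cO_Y$.

The Koszul complex
\[ 0 \longrightarrow S(-5) \longrightarrow S \otimes_k (k f_2 \oplus k f_3)
\longrightarrow S \longrightarrow R \longrightarrow 0 \]
is $\Lambda$-linear, and $k f_2 \oplus k f_3$ is free over $\Lambda$. By Lemma
\ref{lem:coh}, it follows that for $i = 1,2$, the space $H^i(X,L^m)$ has
dimension $1$ if $m = -i$ or $m = 3-i$, and vanishes otherwise. So Theorem
\ref{thm:two} and Corollary \ref{cor:lift} hold for $X$ with the same proofs,
except that $(L^3) = 3$. For $a_i = \theta^{i+1}$ with $\theta$ of degree $7$
over $\bF_2$, this is the divisor $t = 0$ in the fourfold of \cite{WW}.
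\end{example}

\section{Vanishing in odd characteristic}
\label{sec:three}

\begin{theorem}\label{thm:odd}
Let $X$ be a Calabi--Yau threefold in characteristic $p \geq 3$. Then
$H^1(X,L^{-1}) = 0$ for every ample line bundle $L$.
\end{theorem}

For $p \geq 5$, this follows from Proposition \ref{prop:large}. In the rest of
this section, we assume that $p = 3$ and argue by contradiction. By Lemma
\ref{lem:cover}, there are an ample line bundle $L$ and an $L$-covering
$\pi : Y \to X$, where $Y$ is a variety. Its singularities are hypersurface
singularities of multiplicity at most $3$. We set $A = \pi^*(L)$, and use the
same letter for the pull-backs of $A$. Then
\[ \omega_Y \simeq A^{-2}, \qquad \Omega^1_{Y/X} \simeq A, \qquad
d := (A^3) = 3 \, (L^3). \]

\begin{lemma}\label{lem:embdim}
Let $Z \subset \bP^N$ be a closed subvariety with a morphism to $X$. Then $Z$
contains no curve $\Gamma$ such that, at all closed points of $\Gamma$, the
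fiber of $\Omega^1_Z$ has dimension $N$ and that of $\Omega^1_{Z/X}$ has
dimension at most $N-3$.
\end{lemma}

\begin{proof}
On the normalization of such a curve, $\Omega^1_Z$ and $\Omega^1_{\bP^N}$ have
the same pull-back, which embeds into $\cO(-1)^{\oplus (N+1)}$. The pull-back
of $\Omega^1_X$ maps to it with rank $3$, and hence injectively. This is
impossible for a bundle of degree $0$.
\end{proof}

\begin{proposition}\label{prop:normal}
The variety $Y$ is not normal.
\end{proposition}

\begin{proof}
Assume that $Y$ is normal. We claim that $H^1(Y,A^{-m}) = 0$ for all
$m \geq 1$. Otherwise, Lemma \ref{lem:cover} yields a covering of $Y$ which is
an lci variety with canonical bundle $A^{-2-2r}$ for some $r \geq 1$. On this
covering we have $(A^3) = 3d$, contradicting Lemma \ref{lem:index}.

By Serre duality, $H^2(Y,A^m) = H^3(Y,A^m) = 0$ for all $m \geq -1$. In
particular, $H^2(Y,\cO_Y) = 0$. As in the case of smooth Fano threefolds (see
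\cite{SB}), this forces $H^1(Y,\cO_Y) = 0$. Indeed, $\Pic^0(Y)$ is smooth, and
hence an abelian variety by normality. It is killed by $3$, since the norm
sends it to $\Pic^0(X) = 0$. So it is trivial.

Thus, $\chi(\cO_Y) = 1$. By duality, $\chi(Y,A^m)$ is an odd polynomial in
$m+1$, with leading coefficient $d/6$. This yields $\chi(Y,A) = d+2$, and
hence $h^0(Y,A) \geq d+2$. Likewise, $\chi(X,L^m)$ is an odd polynomial in
$m$, so that
\[ 1 = \chi(\cO_Y) = \chi(\cO_X) + \chi(X,L) + \chi(X,L^2)
= 3 \chi(X,L) + (L^3). \]
Therefore, $d \equiv 3 \bmod 9$.

Next, we check that $A$ is very ample. Its base locus is finite by
\eqref{eqn:fujita}. Let $B$ be a one-dimensional intersection of two members
of $\vert A \vert$; then $\omega_B \simeq \cO_B$. The Koszul complex and the
vanishing of $H^1$ and $H^2$ for $\cO_Y$, $A^{-1}$ and $A^{-2}$ show that
$H^0(B,\cO_B) = k$, and that $H^0(Y,A) \to H^0(B,A)$ is surjective. For any
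subcurve $B' \subsetneq B$, the space $H^1(B',\cO_{B'})$ is dual to
$\Hom(\cO_{B'},\cO_B) = 0$, and hence $p_a(B') \leq 0$. As $p_a(B) = 1$ and
$d \geq 3$, we get $A \cdot B' \geq 2 p_a(B') + 1$ for all subcurves
$B' \subset B$. By \cite[Thm.~1.1]{CFHR}, this implies that $A \vert_B$ is
very ample. So $\vert A \vert$ has no base point, and defines a finite
morphism. Every fiber of this morphism lies on some curve $B$ as above. Hence
it is a closed immersion of $Y$ into $\bP^{d+1}$.

A general hyperplane section of $Y$ is a normal Gorenstein surface with ample
anticanonical bundle of degree $d$. By \cite[Thm.~2.2]{HW}, such a surface is
either rational with rational double points, so that $d \leq 9$, or a cone
over an elliptic curve. In the latter case, the vertex has embedding dimension
$d$, so that $d \leq 4$. Thus, $d = 3$ and $Y$ is a cubic in $\bP^4$.

The singular locus of $Y$ is finite by Lemma \ref{lem:embdim}, since
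$\Omega^1_{Y/X}$ is invertible. Let $E$ be the kernel of the surjection
$\Omega^1_{\bP^4} \vert_Y \to \Omega^1_{Y/X} \simeq \cO_Y(1)$, a vector bundle
of rank $3$. The differential of the equation of $Y$ is a section of $E(3)$
which vanishes exactly at the singular points. So $c_3(E(3)) \geq 0$. But
denoting by $h$ the hyperplane class, we have
\[ c(E(3)) = \frac{(1+2h)^5}{(1+3h)(1+4h)} = 1 + 3h + 7h^2 - 5h^3. \]
Hence $c_3(E(3)) = -15$, a contradiction.
\end{proof}

Let $Y' \to Y$ be the normalization; it is a homeomorphism. Since $Y$ is
Cohen--Macaulay, its non-normal locus has pure codimension $1$. So this locus
is the support of a Cartier divisor $\Delta \neq 0$, the pull-back of an
effective divisor on $X$. We have
\begin{equation}\label{eqn:cond}
K_{Y'} \sim -2A - \fc,
\end{equation}
where the conductor $\fc$ is an effective Weil divisor with support the
preimage of $\Delta$. Moreover, \emph{all coefficients of $\fc$ are even}.
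Indeed, at a generic point of $\Delta$, the length of $\cO_{Y'}/\fc$ over
$\cO_Y$ is twice that of $\cO_Y/\fc$, since $Y$ is Gorenstein; and the degree
of the residue field extension is a power of $3$.

\begin{lemma}\label{lem:ruled}
Let $W$ be a normal projective variety with a birational morphism to $Y'$,
such that $-K_W - 2A$ is linearly equivalent to an effective divisor. Then no
dense open subset of $W$ admits a proper morphism onto a surface.
\end{lemma}

\begin{proof}
Assume that there is such a morphism. By Stein factorization, its generic
fiber is a regular proper curve with field of constants a function field $K$
in two variables. Its canonical degree is at most $-2 \deg(A) < 0$. So this
curve has genus $0$ and $\deg(A) = 1$; hence it is $\bP^1_K$. As the scheme of
lines in $Y'$ is projective, we obtain a smooth projective surface $H$ with
function field $K$, a $\bP^1$-bundle $q : \cU \to H$, and a birational
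morphism $\cU \to Y'$ which sends the fibers to lines.

We have $\cU = \bP(V)$, where $V = q_*(A)$ is nef of rank $2$. Let
$v = c_1(V)$. Then $d = v^2 - c_2(V)$ and $K_{\cU} + 2A = q^*(K_H + v)$. By
\eqref{eqn:cond} and the projection formula,
\[ (K_H + v) \cdot v = (K_{\cU} + 2A) \cdot A^2 = - \fc \cdot A^2 \leq -2. \]
In particular, $K_H \cdot v < 0$. So $H$ is birationally ruled. Also,
$H^2(H,V) = 0$, since its dual is $\Hom(V,\omega_H)$, and $V$ is nef while
$K_H$ is not pseudo-effective. If $H$ dominates a curve of positive genus,
then so does $X$, as $k(Y)^3 \subset k(X)$. This contradicts
$H^1(X,\cO_X) = 0$. So $H$ is rational, and Riemann--Roch yields
\[ h^0(Y',A) = h^0(H,V) \geq \chi(H,V)
= 2 + d - \tfrac{1}{2} (K_H + v) \cdot v \geq d+3. \]

By \eqref{eqn:fujita}, equality holds and $\vert A \vert$ has no base point.
So it defines a finite morphism $Y' \to \bP^{d+2}$. The image is
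non-degenerate, and hence has degree at least $d$. Thus, $Y'$ maps
birationally onto a variety of minimal degree. By \cite{EH}, such a threefold
is $\bP^3$, a quadric, the cone over the Veronese surface, or a rational
normal scroll. As $3$ divides $d$, it is a scroll. Scrolls are normal, so we
may identify $Y'$ with its image.

If the vertex of this scroll is empty or a point, then a general line $C$ in a
plane of the ruling lies in the smooth locus, and $K_{Y'} \cdot C = -3$. This
is impossible, since $K_{Y'}$ is divisible by $2$ in the class group. So $Y'$
is the cone over a rational normal curve, with vertex a line $\Gamma$. Its
embedding dimension along $\Gamma$ is $d+2 \geq 5$. Also, $Y'$ is
Cohen--Macaulay, and hence flat of degree $3$ over $X$. So the fibers of
$\Omega^1_{Y'/X}$ have dimension at most $2$. This contradicts Lemma
\ref{lem:embdim}.
\end{proof}

\begin{lemma}\label{lem:vertex}
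There is no point $y \in Y$ such that the lines through $y$ cover $Y$.
\end{lemma}

\begin{proof}
Let $y$ be such a point. Then $d \leq \mult_y(Y) \leq 3$ by Lemma
\ref{lem:curves}, and hence $d = \mult_y(Y) = 3$. Let $Y_1 \to Y$ be the
blow-up of $y$, with exceptional Cartier divisor $E$; then $(E^3) = 3$. As $y$
is a triple point of a divisor in a smooth fourfold, $\omega_{Y_1}$ is the
pull-back of $\omega_Y$. So the normalization $W$ of $Y_1$ satisfies the
assumptions of Lemma \ref{lem:ruled}.

By Lemma \ref{lem:curves} again, there are a smooth projective surface $H$, a
$\bP^1$-bundle $q : \cU \to H$ with a section $E_0$, and a surjective morphism
$\cU \to Y$ which sends the fibers to lines and $E_0$ to $y$. Denote its degree
by $r$. We have $A - E_0 \sim q^*(v)$ for some divisor $v$ on $H$. Since $A$
is trivial on $E_0$, we get $v \cdot \gamma = A^2 \cdot q^*(\gamma) \geq 0$
for any curve $\gamma \subset H$. So $v$ is nef, and likewise
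$(E_0^3) = v^2 = rd = 3r$.

We claim that $\fm_y \cO_{\cU} = \cO_{\cU}(-E_0)$. Let $\widehat{\cU}$ be the
normalized blow-up of the ideal $\fm_y \cO_{\cU}$. It maps to $Y_1$, and the
pull-back of $E$ is $F = E_0 + F'$, where $F'$ is effective and $E_0$ also
denotes its pull-back. As $(F^3) = 3r = (E_0^3)$, we have
\[ F' \cdot (F^2 + F \cdot E_0 + E_0^2) = 0. \]
Each component of $F'$ is sent to $y$. So $-F$ and $-E_0 \sim q^*(v) - A$ are
nef on it, and hence $F' \cdot F^2 = 0$. This means that the image of $F'$ in
$Y_1$ has dimension at most $1$. But $F' \sim F - A + q^*(v)$ is nef over
$Y_1$. The negativity lemma \cite[Lem.~3.39]{KM}, applied to the birational
part of the Stein factorization of $\widehat{\cU} \to Y_1$, yields $F' = 0$.
This proves the claim.

So $\cU \to Y$ lifts to a morphism $\cU \to W$, and $A - E$ has degree $0$ on
the curves of this family. Consider the quotient of $W$ by the family. Then
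$A - E$ has degree $0$ on all curves in its fibers. A fiber of dimension at
least $2$ would contain a surface swept out by curves of the family. This
surface meets the Cartier divisor $E$, and hence contains a curve in $E$, on
which $A - E$ is positive. So the fibers have dimension $1$, contradicting
Lemma \ref{lem:ruled}.
\end{proof}

\begin{lemma}\label{lem:lines}
The variety $Y$ is covered by an irreducible family of lines $C$ such that
$\Delta \cdot C = 0$.
\end{lemma}

\begin{proof}
Let $\Gamma \subset Y$ be the image of the union of the singular curves of
$Y'$. At the generic point of each such curve, the local ring of $Y'$ is
normal and excellent of dimension $2$, and hence has a minimal resolution (see
\cite{Lipman}). Spreading out these resolutions, we obtain a finite set
$T \subset Y$ and a projective birational morphism
$\rho : \widetilde{Y} \to Y \setminus T$, where $\widetilde{Y}$ is smooth. We
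may assume that every divisor contracted by $\rho$ dominates a component of
$\Gamma$. Write
\[ K_{\widetilde{Y}} \sim -2A - G, \]
where $G$ pushes forward to $\fc$. On each minimal resolution, $-G$ is
relatively nef. The intersection form on the exceptional curves is negative
definite, and their union is connected. It follows that $G$ is effective and
that its support contains $\rho^{-1}(\Delta)$. Also, the components of $G$
with coefficient $1$ are sent to $\Gamma$, since the coefficients of $\fc$ are
even.

Let $y \in Y$ be a general point, and $g \in H_y$ a morphism whose image avoids
$T$. Then $g$ lifts to $\widetilde{Y}$. Denoting by $G \cdot g$ the degree of
$G$ on this lift, the deformations in $\widetilde{Y}$ give
\begin{equation}\label{eqn:gain}
\dim H_y \geq 2 \ell(y) + G \cdot g.
\end{equation}
Here $G \cdot g > 0$ whenever the image of $g$ meets $\Delta$.

By Lemma \ref{lem:curves}, we have $2 \ell(y) \leq \dim H_y \leq 4$. Assume
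that $\ell(y) = 2$. Then the curves in a component of $H_y$ cover $Y$. So one
of them meets $\Delta$ without being contained in it, and hence all of them
meet $\Delta$. A general one avoids $T$, since only finitely many pass through
a given point other than $y$. Now \eqref{eqn:gain} gives $\dim H_y \geq 5$, a
contradiction. Thus, $\ell(y) = 1$.

By Lemmas \ref{lem:curves} and \ref{lem:vertex}, for any point $z \in Y$, the
morphisms $\bP^1 \to Y$ of degree $1$ which send $0$ to $z$ form a scheme of
dimension at most $3$. Moreover, the lines through the points of $T$ sweep out
a proper closed subset. As $y$ is general, every $g \in H_y$ avoids $T$.

Assume that some $g \in H_y$ meets $\Delta$. Then $G \cdot g = 1$ by
\eqref{eqn:gain}. So the lift of $g$ lies in a component of
$\Hom(\bP^1,\widetilde{Y})$ of dimension at least $6$. A general member of
this component meets a component of $G$ with coefficient $1$, and hence its
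image in $Y$ meets $\Gamma$. Thus, the morphisms $\bP^1 \to Y$ of degree $1$
which send $0$ to $\Gamma$ form a scheme of dimension at least $5$. But this
scheme has dimension at most $\dim(\Gamma) + 3 \leq 4$, a contradiction.

So the lines through $y$ are disjoint from $\Delta$. As $y$ is general, they
belong to covering families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Lift the family of Lemma \ref{lem:lines} to $Y'$, and let $W^0 \to Z^0$ be the
quotient of $Y'$ by this family. Each of its lines is either contained in
$\Delta$ or disjoint from it. So a general fiber is disjoint from $\Delta$,
and $\dim(Z^0) \geq 1$. Also, $\dim(Z^0) \leq 2$ as the fibers contain lines.
In view of \eqref{eqn:cond} and Lemma \ref{lem:ruled}, $Z^0$ is a curve.

After Stein factorization and shrinking, we may assume that $Z^0$ is smooth
and that $k(Z^0)$ is algebraically closed in $k(Y)$. As $Z^0$ is a curve, a
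general fiber $P$ is then an integral surface. We view $P$ as a Cartier
divisor in the normal variety $Y \setminus \Delta$. It has a trivial normal
bundle, and $\omega_P \simeq A^{-2} \vert_P$.

We first show that $A^2 \cdot P \leq 2$. On the minimal resolution
$\widetilde{P}$ of the normalization of $P$, the divisor $A$ is nef and big,
and $-K_{\widetilde{P}} - 2A$ is effective. So $\widetilde{P}$ is birationally
ruled. If $\widetilde{P} = \bP^2$, then $A^2 = 1$. Otherwise, there is a
fibration of $\widetilde{P}$ with general fiber $\bP^1$, on which $A$ must
have degree $1$. So every singular fiber contains a $(-1)$-curve on which $A$
is trivial. Contracting such curves repeatedly, we reach a $\bP^1$-bundle over
a curve of genus $b$, and hence
$(K_{\widetilde{P}} + A) \cdot A = 2b-2 \geq -2$. Since
$(K_{\widetilde{P}} + 2A) \cdot A \leq 0$, this yields $A^2 \leq 2$ as desired.

Next, we show that $3$ divides $A^2 \cdot P$. The prime divisor $Q = \pi(P)$
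satisfies $\pi^*(Q) = P$ or $\pi^*(Q) = 3P$. In the former case,
$A^2 \cdot P = 3 \, L^2 \cdot Q$. In the latter case,
$A^2 \cdot P = L^2 \cdot Q$. Also, $\cO_Q(Q)$ is numerically trivial, and hence
so is $\omega_Q$. Using the filtration of $\pi_*(\cO_Y)$ and Riemann--Roch on
$Q$, we obtain
\[ 3 \chi(\cO_P) = \chi(\cO_{3P}) = \sum_{j=0}^2 \chi(Q,L^j)
= 3 \chi(\cO_Q) + \tfrac{5}{2} \, L^2 \cdot Q. \]
So $3$ divides $L^2 \cdot Q$.

Since $A^2 \cdot P > 0$, these two assertions contradict each other.
\end{proof}

\end{document}
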